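\documentclass[a4paper]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\sgn}{\mathrm{sgn}\,}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title{Algebraicity of polyhedra and the \\ Euler characteristics of their links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a compact polyhedron of pure dimension, and let $Z\subset X$ be a real algebraic set of smaller dimension containing the singularities of $X$. We prove that the algebraic structure of $Z$ extends to $X$ if and only if half the Euler characteristic of the link is an algebraically constructible function on $Z$ and a counting condition holds in codimension one. This is a converse, in every dimension, to the half-link theorem of McCrory and Parusi\'nski. No cobordism hypothesis is needed. As a consequence, every polyhedron whose links have the Euler characteristics of spheres is homeomorphic to a real algebraic set, and Sullivan's parity condition characterizes real algebraic sets among pseudomanifolds of dimension four. The proof rests on a surgery theory for real varieties over function fields.
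\end{abstract}

\section{The characterization problem: state of the art}

Which compact polyhedra are homeomorphic to real algebraic sets? Work on this question has followed two lines.

The first line constructs algebraic structures, and its tool is cobordism. It gives the theorem of Nash and Tognoli on smooth manifolds \cite{Na,To}. Akbulut and King treated spaces with isolated singularities whose links are smooth boundaries \cite{AKis}, and their work with Taylor covers PL manifolds \cite{AKpl,AT}. Their theory of resolution towers \cite{AK} applies to more general spaces, provided that a topological resolution of a special kind can be found.

The second line finds obstructions, and its tool is the Euler characteristic. Sullivan \cite{Su} proved that links in real analytic sets have even Euler characteristic. Coste and Kurdyka \cite{CK} found congruences modulo higher powers of $2$ for algebraic sets. McCrory and Parusi\'nski \cite{MP1} derived these restrictions from one theorem: on a real algebraic set, half the link of an algebraically constructible function is algebraically constructible.

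The two lines meet in low dimension. Sullivan's condition is sufficient in dimension at most $2$ (see \cite{BD,AK}), and the conditions given by the half-link theorem are sufficient in dimension $3$ (see \cite{AK,MP1}). In dimension $4$ there are at least $2^{43}-43$ independent obstructions \cite{MP2}. For this reason Ghiloni and Tancredi \cite{GT} restricted the question to compact Nash sets, where these obstructions vanish. They proved that such a set is semialgebraically homeomorphic to an algebraic set exactly when it is asymmetric Nash cobordant to a point, and conjectured that this always happens. Their criterion is again one of cobordism.

The constructions for general singular spaces add one stratum at a time. The gap between the two lines therefore appears in the following question.

\vspace{1em}
\noindent\textsl{Extension problem:} \textit{Given an algebraic structure on a subset containing the singularities of a polyhedron, when does it extend to the polyhedron?}
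\vspace{1em}

One might expect the answer to involve the cobordism classes of the links, the characteristic classes of the strata, and the algebraic homology of the given subset. We show that it involves only Euler characteristics.

\section{The results}

Our reference for real algebraic geometry is \cite{BCR}. A semialgebraic set has an \emph{algebraic structure} if it is semialgebraically homeomorphic to a real algebraic set. Suppose that a real algebraic set $Z$ is semialgebraically embedded in $X$. Its structure \emph{extends} to $X$ if there are a real algebraic set $X'$, containing $Z$ as an algebraic subset, and a semialgebraic homeomorphism $X\to X'$ equal to the identity on $Z$.

An integer-valued function on a real algebraic set is \emph{algebraically constructible} if it is a finite sum of signs of polynomials. By \cite{PS}, this agrees with the definition in \cite{MP1}.

\begin{Def}
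Let $X$ be a compact semialgebraic set of pure dimension $d\geq1$. Its \emph{Euler defect} is the function
\[
\kappa(x):=\tfrac12\big(\chi(\lk(x,X))-\chi(S^{d-1})\big).
\]
If $x$ is interior to a $(d-1)$-simplex of a triangulation of $X$, then $n(x)$ denotes the number of $d$-simplices containing $x$. We call $X$ a \emph{pseudomanifold} if $n$ is always $2$.
\end{Def}

Here is the main result.

\begin{Thm}\label{thm:main}
Let $X$ be a compact semialgebraic set of pure dimension $d$. Let $Z\subset X$ be a compact real algebraic set of dimension less than $d$, outside which $\kappa$ vanishes. The structure of $Z$ extends to $X$ if and only if:
\begin{itemize}
\item[$(\mathrm i)$] $\kappa$ is algebraically constructible on $Z$;
\item[$(\mathrm{ii})$] there is a regular map $A\to Z$, with $\dim A<d$, whose fiber over $z$ has exactly $n(z)/2$ points for all $z$ outside a set of dimension less than $d-1$.
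\end{itemize}
\end{Thm}

The set $X\setminus Z$ need not be a manifold, and no resolution of $X$ is assumed. For pseudomanifolds, condition (ii) is automatic, and the theorem lowers the dimension of the problem by three.

\begin{Cor}\label{cor:pseudo}
A compact pseudomanifold of dimension $d$ has an algebraic structure if and only if it contains a compact real algebraic set, empty or of dimension at most $d-3$, which contains the support of $\kappa$ and on which $\kappa$ is algebraically constructible.
\end{Cor}

The next criterion mentions no algebraic data and can be checked by counting faces.

\begin{Thm}\label{thm:cong}
Let $X$ be a finite simplicial complex of pure dimension $d\geq3$. Suppose that the link of every nonempty simplex has even Euler characteristic, and that
\[
\chi(\lk\,\sigma)\equiv\chi(S^{d-k-1})\pmod{2^{k+1}}
\]
for every simplex $\sigma$ of dimension $k\geq2$. Then $X$ has an algebraic structure.
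\end{Thm}

In particular, every semi-Eulerian complex has an algebraic structure; these are the pure complexes in which every such link has the Euler characteristic of the sphere of its dimension. Thus the theorem of Akbulut, King and Taylor on PL manifolds remains true when the links resemble spheres only in their Euler characteristics.

\begin{Cor}\label{cor:four}
Let $X$ be a compact semialgebraic set of one of the following kinds:
\begin{itemize}
\item[$(\mathrm i)$] a pseudomanifold of dimension $4$;
\item[$(\mathrm{ii})$] a set of pure dimension $d\geq3$ which is a topological manifold outside a semialgebraic subset of dimension at most $1$.
\end{itemize}
Then $X$ has an algebraic structure if and only if all its links have even Euler characteristic.
\end{Cor}

Nash sets satisfy Sullivan's condition, so the conjecture of \cite{GT} holds for compact Nash sets of these kinds. We do not prove that conjecture in general: Theorem \ref{thm:main} does not say when a suitable structure on $Z$ exists.

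Let us describe the proof. We start from an algebraic set that has little in common with $X$ except $Z$, and correct it along the strata of $Z$ in order of decreasing dimension. Each correction is a surgery on the links of a stratum $S$. The required surgery varies from one semialgebraic chamber of $S$ to another, and Weierstrass approximation is not available near the walls. Square roots do confine an algebraic handle to a chamber, as in \cite[Theorem 2.8]{MP1}, but they produce many parallel copies of it.

Two devices deal with this. First, the surplus handles are cancelled by handles of the next index, again with a surplus, until only unwanted spheres remain. Second, these spheres are absorbed by $1$-handles attached with multiplicity exactly one. Here we use the fact that a reconnection of a curve can be imitated by two conjugate reconnections of opposite types. The only obstruction to the absorption is the number of spheres, and condition (i) controls that number.

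\section{Proofs of the results}

The first subsection fixes conventions. The next two develop the two devices in families. The fourth passes from families to algebraic sets, and the last two prove the results.

\subsection{Preliminaries}

A \emph{variety} is a Zariski locally closed subset of some $\R^n$; it is biregularly isomorphic to a real algebraic set. Nonsingular varieties have pure dimension. An \emph{equation} of an algebraic subset is the sum of the squares of generators of its ideal. Semialgebraic manifolds are at least of class $C^2$. They can be replaced by Nash manifolds, and smooth constructions on compact ones can be made semialgebraic by approximation \cite{Sh}. Corners are rounded without comment. Cobordism is unoriented.

For a constructible function $\varphi$, let $\Lambda\varphi(x)$ be its Euler integral over the link of $x$. One has $\Lambda\Lambda=2\Lambda$ \cite[Corollary 1.3]{MP1}. Besides resolution of singularities \cite{Hi} and the \L ojasiewicz inequality, we use the following results.

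\begin{itemize}
\item[(A)] Let $Y$ and $Z$ be compact varieties, $E\subset Y$ an algebraic subset and $\pi:E\to Z$ a regular map. Then the structure of $Z$ extends to $Y\cup_\pi Z$ \cite[Proposition 2.6.1]{AK}.
\item[(B)] Algebraically constructible functions are preserved by $\frac12\Lambda$ and by Euler pushforward along regular maps. If $\sigma$ is a semialgebraic subset of a variety, then $2^{\dim\sigma}\one_\sigma$ is algebraically constructible. See \cite[Theorems 2.5 and 2.8]{MP1} and \cite{PS}.
\item[(C)] Consider a Nash manifold with boundary and finitely many Nash submanifolds, which together with the boundary have normal crossings. A proper Nash map onto $\R^l$ that is submersive on the manifold and on all their intersections is Nash trivial, compatibly with them \cite{CS,FKS}.
\end{itemize}

\begin{Lem}\label{lem:cover}
Let $P$ be a Nash manifold, with finitely many Nash functions on it. There are a nonsingular variety $\widehat P$ and a trivial finite Nash covering $\widehat P\to P$ on which these functions become regular. Moreover, there are nowhere zero regular functions $w_1,\dots,w_s$ on $\widehat P$, whose absolute values descend to $P$ and whose signs distinguish the sheets.
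\end{Lem}
\begin{proof}
Embed $P$ as a closed set. By the Artin--Mazur theorem \cite[Theorem 8.4.4]{BCR}, it is a union of connected components of a nonsingular algebraic set $P_1$ on which the functions are regular. By Mostowski's separation theorem \cite[Theorem 2.7.2]{BCR}, some function $\sum_{i<s}a_i\sqrt{g_i}$, with $a_i$ and $g_i>0$ polynomials, is positive on $P$ and negative on $P_1\setminus P$. Define $\widehat P\subset P_1\times\R^s$ by $w_i^4=g_i$ for $i<s$ and $w_s^2=\sum_{i<s}a_iw_i^2$.
\end{proof}

Fix $l\geq0$. A \emph{family} is a nonsingular variety $V$ with a regular map to $\R^l$. We freely delete proper algebraic subsets of $\R^l$, so statements about the fibers $V_u$ concern generic $u$. A family is thus given by a smooth affine scheme over $K=\R(u)$. For families, the words dimension, compact, finite, proper, tangent and regular value refer to the fibers. By resolution, every family is open in a compact one. We make two kinds of choices.

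\begin{itemize}
\item[(P1)] By (C), transverse semialgebraic families of hypersurfaces in a compact family are trivial over finitely many open cells with dense union. A submanifold chosen in one fiber over each cell therefore extends to a semialgebraic family of constant isotopy type. To make it avoid a closed semialgebraic set, include among the hypersurfaces the boundary of a small regular neighborhood of that set.
\item[(P2)] A \emph{small parameter} $\eps$ is a generically positive element of $K$ lying below a semialgebraic threshold, under which the inequalities and transversality conditions in question hold. If these hold in each fiber for all small positive numbers, such an element exists by the \L ojasiewicz inequality. \emph{Large parameters} $R$ are chosen likewise.
\end{itemize}

Suppose that a regular function $f$ on a family generates the ideal of a compact hypersurface $V$ along $V$. Its other zeros form an algebraic set disjoint from $V$. By deleting that set and multiplying $f$ by a positive regular function, we make $f$ proper with zero set $V$. We call this \emph{cleaning} $f$.

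We must also record where constructions take place. Fix a nonempty open semialgebraic set $B\subset\R^l$ and a semialgebraic family $(J_u)_{u\in B}$ of finite, possibly empty, unions of disjoint bounded open intervals. Our families carry a function $y$, which is regular when the family is algebraic. A set is \emph{placed} if $y$ maps its fiber over $u\in B$ into $J_u$. Topological data are prescribed, and topological conclusions are asserted, only over $B$.

\subsection{Surgery in families, up to spheres}

Let $E$ be a compact subset of a closed manifold $V$. A \emph{cobordism rel $E$} from $V$ to $M$ is a cobordism $W$ with an open embedding of $O\times[0,1]$, where $O$ is a neighborhood of $E$ in $V$, $O\times0$ is identified with $O$, and $O\times1\subset M$. We may shrink $O$. Two such embeddings that agree on $E\times[0,1]$ are then isotopic, by interpolation of their vector fields.

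\begin{Def}
Let $V$ be a compact family of dimension $m$ and $E\subset V$ an algebraic subset. An \emph{algebraic cobordism rel $E$} from $V$ to $V'$ is a family $\Omega$ of dimension $m+1$ with proper regular functions $f,f'$, both having $0$ as a regular value, such that
\[
V=\{f=0\},\quad V'=\{f'=0\},\quad V\cap V'=E,\quad \{f\leq0\}\subset\{f'\leq0\},
\]
and $\{ff'\leq0\}$ is compact. Its \emph{trace} is
\[
T:=\{(x,\theta)\in\Omega\times[0,1]\mid(1-\theta)f(x)+\theta f'(x)=0\}.
\]
\end{Def}

Along $E$, the differentials of $f$ and $f'$ are positively proportional. Hence $T_u$ is a cobordism rel $E_u$. It is obtained from $\{ff'\leq0\}$ by adding a collar.

Let $H=\{f=0\}$ be a regular level. An \emph{adapted neighborhood} of a submanifold $A$ transverse to $H$ is a product neighborhood $A\times\R^c$ on which $\sgn f$ does not depend on the second factor.

\begin{Lem}\label{lem:parallel}
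Let $f$ be a regular function on a family $\Omega$, with regular level $H=\{f=0\}$. Let $A\subset\Omega$ be a semialgebraic family of closed submanifolds with adapted neighborhoods $A_u\times\R^c$, where $c\geq1$. There is a compact nonsingular algebraic subfamily $A'$ such that $A'_u$ is carried to $A_u\times F$, with $F$ finite and nonempty, by an isotopy supported in that neighborhood and preserving $H$.
\end{Lem}
\begin{proof}
We may suppose that $\Omega$ is compact. We organize the proof into three steps.

\textit{Step I.} Suppose that $A=\{\varphi=0\}$ is a regular level of a Nash function. Apply Lemma \ref{lem:cover} to $\varphi$ and the coordinates of $\Omega$, and put $h=\varphi-\sum_i\eps^iw_i$. Let $\phi$ be the product of the values of $h$ on the sheets. For small $\eps$, the set $A_1=\{\phi=0\}$ is a regular level consisting of parallel copies of $A$.

Let $N$ be the norm of $h$ down to the rational functions on $\Omega$, multiplied by a square so as to be regular. Nonreal sheets contribute to the norm in conjugate pairs, so $N\phi\geq0$. On the fibers, $N$ vanishes to order at most some integer $\nu$. It may have degenerate zeros, which we remove next.

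\textit{Step II.} Embed $\Omega$ in a euclidean space. For $x\in\Omega_u$, let $e_x$ be the local inverse of the orthogonal projection of $\Omega_u$ to $T_x\Omega_u$. Let $P_{x,\eta}$ be the Taylor polynomial of degree $\nu$ of $z\mapsto N(e_x(\eta z))$. Put
\[
g(x):=\int_{T_x\Omega_u}P_{x,\eta}\,d\gamma,
\]
where $\gamma$ is the standard Gaussian measure. Implicit differentiation shows that $g$ is regular.

Work in one fiber, and rescale $\phi$ so that $|\nabla\phi|=1$ on $A_1$. Take sequences $x_j\to x$ and $\eta_j\to0$. The norm $m_j$ of $P_{x_j,\eta_j}$ is at least a constant times $\eta_j^\nu$, while the Taylor remainder is $O(\eta_j^{\nu+1})$. Along a subsequence, we therefore have
\[
m_j^{-1}N(e_{x_j}(\eta_jz))\to P(z),\qquad
m_j^{-1}g(e_{x_j}(\eta_jw))\to G(w):=\int P(w+z)\,d\gamma(z),
\]
with derivatives on compact sets, where $P$ is a polynomial of norm $1$ and degree at most $\nu$.

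If $\phi(x_j)/\eta_j\to\pm\infty$, then $\pm P\geq0$, so $\pm G(0)>0$. Otherwise we may assume that $\phi(e_{x_j}(\eta_jz))/\eta_j$ converges to $L(z)=b+\langle v,z\rangle$, with $v=\nabla\phi(x)$ a unit vector. Then $LP\geq0$. If $G(0)=0$, Gaussian integration by parts gives
\[
\partial_vG(0)=\int\langle v,z\rangle P\,d\gamma=\int LP\,d\gamma=\int|LP|\,d\gamma.
\]
The last integral is bounded below, and $|\nabla G(0)|$ is bounded above, by positive constants depending only on $\nu$ and the dimension.

Consequently there is $\delta>0$, independent of the embedding, with the following property. For small $\eta$, the function $g$ has the sign of $\phi$ outside any prescribed neighborhood of $A_1$, and $\langle\nabla g,\nabla\phi\rangle>\delta|\nabla g|$ at its zeros.

Choose the embedding with $Rf$ among its coordinates, for large $R$. Along $A_1\cap H$, the vector $\nabla\phi$ is then nearly tangent to $H$. So there is a vector field near $A_1$, tangent to $H$ and within $\delta$ of $\nabla\phi$. Each of its trajectories crosses $\{g=0\}$ exactly once, transversally. Thus $A'=\{g=0\}$ works.

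\textit{Step III.} In general, apply the preceding steps to the tube $A\times S^{c-1}$, which bounds a compact region. This gives a compact family $\Omega'$ of parallel tubes. If $c=1$, we are done. Otherwise apply induction on $c$ to a copy of $A\times\{\mathrm{point}\}$ in $\Omega'$, chosen by (P1).
\end{proof}

The formula in the next lemma is a variant of the algebraic regular neighborhoods of Akbulut and King \cite{AKis}.

\begin{Lem}\label{lem:surgery}
Let $f$ be proper on $\Omega$, with regular level $H=\{f=0\}$, and let $E\subset H$ be algebraic. Let $A$ be a compact nonsingular subfamily of positive codimension, transverse to $H$ and disjoint from $E$. There is an algebraic cobordism $(\Omega,f,f')$ rel $E$ such that, up to a small isotopy, $\{f'\leq0\}$ is the union of $\{f\leq0\}$ and a thin tubular neighborhood of $A$.
\end{Lem}
\begin{proof}
Let $a,q$ be equations of $A,E$. Multiply them by positive functions so that $q$ is bounded and $a\geq1$ outside a compact set. Put $f'=af-\eps q$. Away from $A$, its zero set is a small graph over $H$, tangent to $H$ along $E$. Near $A$, the Morse--Bott lemma gives a tubular neighborhood, with normal coordinate $v$, in which $a/q=|v|^2$ and, near $H$, $f$ does not depend on $v$. There the equation reads $f|v|^2=\eps$.
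\end{proof}

\begin{Lem}\label{lem:ambient}
Let $V$ be a compact placed family of dimension $m$. Let $W$ be a semialgebraic family of placed cobordisms starting at $V$. There is a family $\Omega\supset V$ of dimension $m+1$, with a proper regular function $f$ having $V=\{f=0\}$ as a regular level, such that $W_u$ embeds in $\{f\geq0\}$, relative to $V_u$ and with placed image.
\end{Lem}
\begin{proof}
Embed $V$ in $\R^l\times\R^N$, for large $N$, with $y$ as a coordinate. Extend this to an embedding of $W_u$ in $\R^N\times[0,\infty)$ which is a product near $V_u$ and has placed image. Let $G$ be the Grassmannian of $(m+1)$-planes in $\R^{N+1}$. Let $\mathcal G$ be the total space of the sum of its tautological bundle and its normal bundle in some euclidean space. Using the Gauss map, embed $W_u$ in the fiber of
\[
\Omega_0:=\R^l\times\R^{N+1}\times\mathcal G.
\]
Its normal bundle is the sum of $TW_u^\perp$, $TW_u$ and a trivial bundle. So it has a framing $e_1,\dots,e_c$ which is regular along $V$. Let $e_0$ be the inward vector of $W$ along $V$. Choose regular functions $z_0,\dots,z_c$ vanishing on $V$, with differentials dual to $e_0,\dots,e_c$.

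We construct families $\Omega_0\supset\Omega_1\supset\dots\supset\Omega_c\supset V$, each a hypersurface in the preceding one. The fibers of $\Omega_i$ will contain a placed framed copy of $W_u$, whose inward vector and framing along $V$ are $e_i$ and $e_{i+1},\dots,e_c$.

Given $\Omega_i$ with $i<c$, put $f=z_i+Rq$, where $q$ is an equation of $V$. We may take $z_i$ bounded and $q$ proper. For large $R$, the zero set of $f$ is a bundle of small spheres containing $V$, and we may assume that $f>0$ on $W\setminus V$. Enlarge $W$ to $W^+$ by short external collars, and take a placed adapted neighborhood $W^+\times\R^{c-i}$. Let
\[
A:=\partial(W^+\times[1,2]),
\]
where $[1,2]$ lies on the first axis of $\R^{c-i}$. Apply (P1) and Lemma \ref{lem:parallel} to $A$, and then Lemma \ref{lem:surgery} to the resulting $A'$, with $E=V$. Let $\Omega_{i+1}=\{f'=0\}$.

Up to isotopy, this hypersurface contains
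\[
\big(V\times(\R^{c-i}\setminus D)\big)\cup(W\times\partial D),
\]
where $D$ is a nonempty union of small disjoint open balls centered on the positive first axis. Let $v$ be the first point of $\partial D$ on that axis. Then $(V\times[0,v])\cup(W\times\{v\})$ is a copy of $W$. It leaves $V$ in the direction $e_{i+1}$ and is framed by the remaining axes, as required.

Finally take $\Omega=\Omega_c$ and $f=z_c+Rq$, and clean $f$.
\end{proof}

\begin{Prop}\label{prop:spheres}
Let $V$ be a compact placed family, $E\subset V$ an algebraic subset, and $W$ a semialgebraic family of placed cobordisms rel $E$ from $V$ to $M$. There is an algebraic cobordism rel $E$ starting at $V$, whose trace is placed and is diffeomorphic, rel $V_u$ and $E_u$, to $W_u$ minus finitely many open balls. In particular, $V'_u$ is the disjoint union of $M_u$ and standard spheres.
\end{Prop}
\begin{proof}
Take $(\Omega,f)$ from Lemma \ref{lem:ambient}, and put $f_0=f$ and $m=\dim V$. We construct $f_1,\dots,f_{m+1}$ such that $W\cap\{f_j\geq0\}$ is built on $\{f_j=0\}$ with handles of index at least $j$, all away from $E\times[0,1]$.

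Given $f_j$ with $j\leq m$, let $D$ be the union of the cores of the $j$-handles, prolonged slightly into $\{f_j<0\}$. Thicken it in one normal direction and put $A=\partial(D\times[0,1])$. Choose $A$ in a family by (P1), and apply Lemmas \ref{lem:parallel} and \ref{lem:surgery} to obtain $f_{j+1}$.

From each handle $D^j\times D^{m+1-j}$, this removes a neighborhood of $D^j\times F$, with $F$ finite and nonempty. Join the points of $F$ by a tree in $D^{m+1-j}$. What remains of the handle consists of one $(j+1)$-handle for each edge of the tree, and a collar. This proves the inductive assertion.

At the end only $(m+1)$-handles remain. These are the required balls, and $f'=f_{m+1}$.
\end{proof}

\subsection{Absorption of the spheres}

We need a way to thicken singular schemes over $K$.

\begin{Lem}\label{lem:thick}
Let $Y$ be an affine $K$-scheme of finite type, and let $\mathcal E\to\Omega^1_{Y/K}$ be a surjection from a vector bundle of rank $n$. Then $Y$ is a closed subscheme of a smooth affine $K$-scheme of dimension $n$, whose cotangent bundle restricts to $\mathcal E$ compatibly with this surjection.
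\end{Lem}
\begin{proof}
Embed $Y$ in $\mathbb A^N$, with ideal $I$, and lift the $dx_i$ to $\mathcal E$. After adding coordinates that vanish on $Y$, we may assume that the lifts generate $\mathcal E$. The kernel of $\mathcal O_Y^N\to\mathcal E$ is spanned by the rows of an idempotent matrix $p$. These rows vanish in $\Omega^1_{Y/K}$, so there is $G\in I^{\oplus N}$ with $dG|_Y=p$.

Extend $p$ to a polynomial matrix $\tilde p$. The scheme of pairs $(x,p')$, with $p'$ idempotent and commuting with $\tilde p(x)$, is \'etale over $\mathbb A^N$ along the graph of $p$. On it, $p'G$ is a section of the bundle $\mathrm{im}\,p'$, of rank $N-n$. It vanishes on $Y$ and is transverse to zero along $Y$. Take an affine neighborhood of $Y$ in its zero scheme.
\end{proof}

In the next lemma there are no surplus copies and no unwanted circles.

\begin{Lem}\label{lem:match}
Let $A$ be a finite placed family. Suppose that the points of $A_u$, for $u\in B$, are partitioned semialgebraically into pairs, each lying over one interval of $J_u$. There are a compact family of curves $\Gamma\supset A$, an extension of $y$, and a regular function $h$ with simple zeros exactly on $A$, such that $\{h\geq0\}$ is placed and consists, over $B$, of one arc joining the points of each pair.
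\end{Lem}
\begin{proof}
\textit{Step I.} A small perturbation of $y$ separates the complex points of $A$ and embeds $A$ in $\mathbb A^1\subset\mathbb P^1$. Its monic polynomial $P(x)$ has even degree $2e$. Put $h=-P(x)/(1+x^2)^e$. Extend $y$ from $A$ to a regular function on $\mathbb P^1$ close to $x$ on $J_u$. Each interval contains an even number of points of $A_u$, so $\{h\geq0\}$ is a placed union of arcs. We must change the pairing that they define.

For distinct $p,q\in\R$ and $\sigma\neq0$, the \emph{switch} $(p,q,\sigma)$ identifies $p$ with $q$ and smooths the node as $(x-p)(x'-q)=\eps\sigma$. If $\sigma>0$, it joins the right side of $p$ to the right side of $q$, and the left side to the left side. If $\sigma<0$, it joins opposite sides. A switch between two different arcs produces two arcs, and its two signs give the two other pairings of their ends. So a semialgebraic family of finite sets of switches, at distinct points of $\{h>0\}$, gives the required pairing. Each switch stays within one interval.

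\textit{Step II.} We make this family algebraic. The key fact is that, for $g>0$ and small $\eps$, the switch $(p,q,\sigma)$ has the same effect as the two switches
\begin{equation}\label{eq:double}
(p+\eps w,\ q+\eps\sigma w,\ \sigma w),\qquad w=\pm\sqrt g.
\end{equation}
By reflection at $q$, it suffices to check this for $\sigma>0$. Write the new points as $p_1<p_2$ and $q_1<q_2$. The switch at $(p_2,q_2)$ is positive and joins the two outer right sides. The switch at $(p_1,q_1)$ is negative. A path arriving at $p_1$ from the left runs from $q_1$ to $q_2$, then from $p_2$ back to $p_1$, and leaves $q_1$ to the left. So the two outer left sides are joined, and both middle segments have been used.

The Zariski closure of our family of triples $(p,q,\sigma)$ is a finite family $C$. The switches we want form a semialgebraic subset of $C$. Generically, this is a disjoint union of sets $\{g_1>0,\dots,g_s>0\}$, with the $g_i$ nowhere zero on $C$. For each such set, adjoin $\sqrt{g_1},\dots,\sqrt{g_s}$ in turn, applying \eqref{eq:double} each time with a smaller parameter. No real point survives above an unwanted triple. Above a wanted triple there are $2^s$ switches, with the same total effect as that triple. We obtain a finite family $\widehat C$, with regular functions $p,q,\sigma$, all of whose real points are to be used.

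\textit{Step III.} Perturb $p$ and $q$ so that they embed two copies of the scheme $\widehat C$ in $\mathbb P^1$, disjoint from each other and from $A$. We can make $(h,y)$ agree on these copies. Indeed, add $\psi/(1+Ra)$ to it, where $a$ is an equation of $q(\widehat C)$, and $\psi$ equals the required correction on $q(\widehat C)$, vanishes on $p(\widehat C)$, and vanishes doubly on $A$. For large $R$, convexity of the intervals shows that $\{h\geq0\}$ is unchanged and remains placed.

Identify the two copies, in an affine open set containing them, $A$ and all real points. This gives a nodal curve $Y$ over $K$ carrying $h$ and $y$. A class in $\mathrm{Ext}^1(\Omega^1_{Y/K},\mathcal O_Y)$ that generates at each node gives an extension
\[
0\to\mathcal O_Y\to\mathcal E\to\Omega^1_{Y/K}\to0
\]
with $\mathcal E$ locally free, as in Serre's construction. By Lemma \ref{lem:thick}, $Y$ lies in a family of surfaces and has trivial conormal bundle. After cleaning, its ideal is generated by a proper function $F$.

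At the nodes, $F$ has leading term $c(x-p)(x'-q)$, with $c$ a unit on $\widehat C$. Choose a bounded regular function $G$ equal to $c\sigma$ at the nodes and to zero on $A$. Extend $h$ and $y$ to the surface. For small $\eps$, the curve $\Gamma=\{F=\eps G\}$ contains $A$ and realizes all the switches.
\end{proof}

\begin{Prop}\label{prop:absorb}
Let $V$ be a compact placed family of dimension $m\geq1$, and let $E\subset V$ be algebraic. Suppose that $V_u$ is semialgebraically decomposed into $M_u\supset E_u$ and some standard spheres. Let $A\subset V\setminus E$ be a finite algebraic subfamily. Assume that, over each interval of $J_u$, it meets $M_u$ and every sphere, and has twice as many points as there are spheres. Then there is an algebraic cobordism rel $E$ starting at $V$, whose trace is placed and becomes $M_u\times[0,1]$ when the spheres are capped by balls.
\end{Prop}
\begin{proof}
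Over an interval with $b$ spheres, regard the spheres and the part of $M_u$ over it as $b+1$ vertices. Regard the points of $A_u$ as half-edges. The degrees are positive and have sum $2b$, so the half-edges can be paired to form a tree. Apply Lemma \ref{lem:match} to such a pairing.

Let $Y=V\cup_A\Gamma$. Glue the bundles $T^*V\oplus\mathcal O$ and $\mathcal O^m\oplus T^*\Gamma$ along $A$, using a basis of $T^*V|_A$ and the basis $dh$ of $T^*\Gamma|_A$. The result surjects onto $\Omega^1_{Y/K}$. Lemma \ref{lem:thick} gives a family $\Omega$ of dimension $m+1$ in which $\Gamma$ crosses $V$ transversally along $A$.

Choose $f$ vanishing on $V$, with differential the generator of the summand $\mathcal O$. Then $h-f|_\Gamma$ vanishes doubly on $A$. Adding an element of the square of the ideal of $V$, we obtain $f|_\Gamma=h$. Clean $f$; this deletes no point of $\Gamma$. Extend $y$, and apply Lemma \ref{lem:surgery} to $\Gamma$. It attaches one $1$-handle for each edge of the trees. These handles cancel the capping balls.
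\end{proof}

\subsection{From families to algebraic sets}

Fix a compact real algebraic set $Z\subset\R^n$, with $n>\dim Z$, and an algebraic subset $S\subset Z$.

\begin{Def}
A \emph{piece over $S$} is a semialgebraic manifold $P$, with a closed nowhere dense semialgebraic subset $E$, and bounded continuous semialgebraic maps $\pi:P\to\R^n$ and $r:P\to(0,\infty)$. We require that $r$ is proper, that $\pi(E)\subset Z\setminus S$, and that $\dist(\pi,S)\to0$ as $r\to0$. If $S$ is empty, this means that $P$ is compact. The piece is \emph{algebraic} if $P$ is a nonsingular variety, $E$ is algebraic, and $\pi,r$ are regular.

A \emph{cobordism of pieces} from $U$ to $M$ is a piece $W$ whose boundary is the disjoint union of $U$, $M$ and a closed manifold. It must contain an open product $O\times[0,1]$ from $U$ to $M$, where $O$ is a neighborhood of $E\subset U$. Its distinguished subset is $E\times[0,1]$, on which $\pi$ and $r$ do not depend on the second factor.
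\end{Def}

Let $|P|$ be obtained from $Z\sqcup P$ by identifying each $e\in E$ with $\pi(e)$, and letting a sequence with $r\to0$ converge to the limit of its images under $\pi$. This is a compact semialgebraic set containing $Z$. An algebraic piece $U$ has, by resolution, a compact nonsingular completion $\overline U$ to which $\pi,r$ extend, with $\overline U\setminus U=\{r=0\}$. By (A), the structure of $Z$ extends to $|U|$.

Suppose that $S$ has dimension $k\geq0$. Choose linear coordinates $(t,y,\dots)$ on $\R^n$, with $t\in\R^k$, such that $t$ is finite on the complexification of $S$ and $y$ is injective on its generic fibers. Through $\pi$ and $r$, a piece is a family over $u=(t,r)\in\R^{k+1}$ carrying a function $y$. On a cobordism starting at an algebraic piece $U$, we first perturb $\pi,r$ so that they are differentiable and constant along the product segments near $E\times[0,1]$. This can be done without changing $U$ or the spaces $|\cdot|$.

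We take
\[
B=\{(t,r)\mid |r|<r_0(t)\},
\]
where $r_0\geq0$ is a nonzero regular function, decreased whenever necessary. For $r<0$, put $J_u=\emptyset$. For $r>0$, let $J_u$ have one interval around $y(p)$ for each $p\in S_t$. We choose these to shrink to $y(p)$ as $r\to0$, and so that the pieces under consideration are placed.

The part of the fiber of $P$ over the interval around $y(p)$ is the \emph{slice} $P_p$. Local triviality along $S$ gives, for generic $p$,
\begin{equation}\label{eq:link}
\chi(\lk(p,|P|))=\chi(\lk(p,Z))+(-1)^k\big(\chi(P_p)-\chi(E_p)\big).
\end{equation}
Call a function of $p$ \emph{good} if it agrees with an algebraically constructible function on $S$ outside a set of dimension less than $k$.

\begin{Lem}\label{lem:good}
Let $\psi$ be an algebraically constructible function on a family over $(t,r)$, with compact placed support. Its Euler integral over the slice at $p$ is twice a good function.
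\end{Lem}
\begin{proof}
Let $\varphi$ be the pushforward of $\psi$ by $(t,r,y)$, taken to be zero on $r=0$. Near $(t,0,y(p))$, with $p$ generic, it vanishes for $r\leq0$ and is locally trivial in $t$. So the integral is $(-1)^k\Lambda\varphi(t,0,y(p))$. Apply (B).
\end{proof}

The next lemma performs an algebraic cobordism near the generic points of $S$ and turns it off elsewhere. The treatment of the special fibers is in the spirit of Tougeron's implicit function theorem.

\begin{Lem}\label{lem:global}
Let $U$ be an algebraic piece over $S$. Let $(\Omega,f,f')$ be an algebraic cobordism rel $E$ starting at the family $U$, with placed trace $T$. There are an algebraic piece $U'$ and a cobordism of pieces from $U$ to $U'$ whose slices are diffeomorphic to the $T_p$, rel $U_p$ and $E_p$.
\end{Lem}
\begin{proof}
\textit{Step I.} By interpolation, choose $\gamma(t,y)\in\R^n$, polynomial in $y$ and rational in $t$, with $\gamma(t,y(p))=p$ for $p\in S_t$. Let $\tilde\pi$ be a regular extension of $\pi$ to $\Omega$. We take both maps to have first coordinates $t$. For large $R$, the extension
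\[
\pi:=\gamma+\frac{\tilde\pi-\gamma}{1+Rf^2}
\]
tends to $p$ on $T_p$ as $r\to0$. After shrinking $B$, we have $\dist(\pi,S)\leq r^\alpha$ on the trace over $B$, for some $\alpha>0$.

Choose a polynomial $s(t,r)\geq0$, not divisible by $r$, such that $\Omega$ is defined and all generic properties hold over $\{rs\neq0\}$. Shrink $B$ so that $s\neq0$ on $\overline B\cap\{r\neq0\}$, and multiply $s$ by the square of the numerator of $r_0$. Restrict $\Omega$ to $\{rs\neq0\}$ and put $V=U\cap\{s\neq0\}$. Embed $U$ as a closed algebraic set, with $\pi,r,1/r$ among its coordinates. Extend these coordinates to $\Omega$, and add coordinates vanishing on $V$, so that $\Omega$ is embedded in the same space.

There is an algebraic subset $\Delta$ of the complexification $U_\C$, defined over $\R$ and with real part $U\setminus V$, outside which the following hold:
\begin{itemize}
\item $U_\C$ and $\Omega_\C$ are smooth over the base;
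\item $f,f'$ are regular, and $f$ generates the ideal of $U_\C$ in $\Omega_\C$;
\item the standard quadratic form is nondegenerate on the tangent spaces of the fibers of $U_\C$.
\end{itemize}
Let $D$ be a sum of squares of real polynomials defining $\Delta$. It is positive on $\Omega$. We will choose exponents $\nu,\mu$ and a regular function $w(t,r)$, positive where $s\neq0$, and consider
\begin{equation}\label{eq:pencil}
r^{2\mu}f+\theta wD^\nu f'=0,\qquad\theta\in[0,1].
\end{equation}
Let $\mathcal T$ be the union of its solution set in $\Omega\times[0,1]$ and $(U\setminus V)\times[0,1]$.

\textit{Step II.} For $x\in U_\C\setminus\Delta$, intersect the fiber of $\Omega_\C$ with the affine normal space at $x$ to the fiber of $U_\C$. This gives a curve germ $c_x(\lambda)$, parametrized by $f=\lambda$. By the \L ojasiewicz inequality, there is an integer $e$ with the following property. For complex $x$ near any point of $U\setminus V$, with $D(x)\neq0$, the curve is holomorphic on $|\lambda|\leq|D(x)|^e$, and there
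\[
|c_x(\lambda)-x|\leq|D(x)|^2,\qquad|f'(c_x(\lambda))|\leq|D(x)|^{-e}.
\]
Fix $\nu>2e$. Whatever $\mu$ and $w$ are, Rouch\'e's theorem gives a unique solution $\iota(x,\theta)$ of \eqref{eq:pencil} on this disk, once $D(x)$ is small. It is holomorphic, and $\iota(x,\theta)-x=O(D(x)^2)$. By Riemann's extension theorem, $\iota$ extends across $D=0$, where it agrees with the inclusion to first order. It fixes $E$.

Next choose $\mu$ so large that, for generic fixed $t$ and $r\to0$, equation \eqref{eq:pencil} is a small $C^1$ perturbation of $f'=0$ whenever $\theta w$ has a positive limit. Finally put
\[
w=c\,s^a(1+|t|^2+r^2)^{-a'}.
\]
We choose $a,a'$ large and $c>0$ small so that, outside $B$, the equation is a small $C^1$ perturbation of $f=0$ for all $\theta$. Its solution sets there are graphs over $V$ along the curves $c_x$, at distance at most $r$. Both choices are possible by the \L ojasiewicz inequality. They are compatible because $w(t,0)>0$ for generic $t$.

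\textit{Step III.} Over $s\neq0$, the set $\mathcal T$ is a manifold for the same reason as a trace. Near $(U\setminus V)\times[0,1]$ it is parametrized by $\iota$. So it is a Nash manifold, and the curves $c_x$ give a product neighborhood of $E\times[0,1]$. The estimates over $B$ and outside $B$ show that it is a piece.

Let $\theta_1>0$ be a regular value of $\theta$, and let $U'$ be its level. The part $0\leq\theta\leq\theta_1$ is a cobordism from $U$ to $U'$. By the choice of $\mu$, it has the required slices after $B$ is shrunk.

The set $U'$ is a closed Nash submanifold and is Zariski constructible. As in the proof of the Artin--Mazur theorem, it lifts to an open and closed subset of the nonsingular real locus of the normalization of its Zariski closure. The lift is dense because $U'$ is constructible. It is therefore the whole locus, and it makes $U'$ an algebraic piece.
\end{proof}

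\subsection{Proof of Theorem \ref{thm:main}}

We first show that $Z$ may be enlarged to a skeleton.

\begin{Lem}\label{lem:skeleton}
Let $X$ be compact of pure dimension $d$, let $Z\subset X$ be a compact real algebraic set of smaller dimension, and triangulate $(X,Z)$. There is a subdivision into a regular semialgebraic cell complex such that the structure of $Z$ extends to its $(d-1)$-skeleton.
\end{Lem}
\begin{proof}
Suppose that $Z$ already contains the $(j-1)$-skeleton, where $j<d$. Let $\sigma$ be a $j$-cell not in $Z$, identified with the unit ball. On its interior, take $r=1-|x|^2$ and a Nash map $\pi$ which extends continuously by the attaching map. Such a map exists by Efroymson's approximation theorem \cite[Theorem 8.8.4]{BCR}. Lemma \ref{lem:cover} gives an algebraic piece over $Z$ made of finitely many copies of this interior. So the structure extends to the union of $Z$ and several copies of $\sigma$ with common boundary.

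By purity, $\sigma$ is a face of a $(j+1)$-cell. Embed the additional copies in that cell, parallel to $\sigma$. They subdivide it into $(j+1)$-cells. Do this for each $\sigma$, and proceed by induction on $j$.
\end{proof}

\begin{proof}[Proof of necessity]
Condition (i) follows from (B). For (ii), resolve $X$ and let $A$ be the preimage of $Z$. Over a generic point of a $(d-1)$-simplex of $Z$, the set $A$ is a smooth hypersurface mapping to $Z$ by local diffeomorphisms. Each point of the fiber accounts for two of the $n(z)$ sheets of $X$.
\end{proof}

\begin{proof}[Proof of sufficiency]
By Lemma \ref{lem:skeleton}, we may assume that $Z$ is the $(d-1)$-skeleton of a regular cell decomposition. The hypotheses persist, since on the added cells $\kappa=0$ and hence $n=2$. We consider the following assertion about an algebraic subset $S\subset Z$.

\begin{itemize}
\item[$(*_S)$] There are an algebraic piece $U$ and a piece $M$ over $S$, both of dimension $d$, a cobordism of pieces $W$ from $U$ to $M$, and a semialgebraic homeomorphism $|M|\to X$ equal to the identity on $Z$.
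\end{itemize}

We prove $(*_Z)$, then lower the dimension of $S$ repeatedly, and finally conclude from $(*_\emptyset)$.

\textit{Step I: the initial cobordism.} Let $M$ be the union of the open $d$-cells, with $E=\emptyset$ and $\pi$ an extension of the attaching map. Since $n$ is even, the attaching map $\bigsqcup S^{d-1}\to Z$ sends the fundamental class to zero modulo $2$. Spheres have no Stiefel--Whitney classes in positive degree. Thus all characteristic numbers of this map vanish, and it bounds a map $Q\to Z$ \cite[Theorem 17.2]{CF}. The manifold
\[
\Big(\big(Q\cup\textstyle\bigsqcup D^d\big)\times[0,1]\Big)\setminus(Q\times0)
\]
is a piece over $Z$, whose boundary is $M$ together with a closed manifold.

By resolution, take the variety $A$ in (ii) to be compact and nonsingular of dimension $d-1$. Put $U=A\times\R$, with $r=1/(1+x^2)$. It bounds the product of $A$ and a half-plane. The disjoint union of these two cobordisms proves $(*_Z)$. Both $U_p$ and $M_p$ have $n(p)$ points.

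Now assume $(*_S)$, and put $k=\dim S$ and $m=d-k-1$. In Steps II--IV we arrange that:
\begin{itemize}
\item[$(**)$] for generic $p\in S$, the slice $W_p$ is bordant to a product cobordism, relative to its boundary and to a neighborhood of $E_p\times[0,1]$.
\end{itemize}
The case $m=0$ occurs only for the initial pieces. There $(**)$ holds because $U_p$ and $M_p$ have the same cardinality and closed curves bound. So assume $m\geq1$. By purity, $M_p$ is nonempty.

\textit{Step II: the function $\chi(W_p,U_p)$ can be made good.} If $m$ is even, then \eqref{eq:link} gives
\[
2\chi(W_p,U_p)=\chi(M_p)-\chi(U_p)=(-1)^k\big(\chi(\lk(p,X))-\chi(\lk(p,|U|))\big).
\]
This is twice a good function, by hypothesis (i) and by (B) applied to $|U|$.

If $m$ is odd, we change $W$ so that the function vanishes. Let $\varphi$ be the characteristic function of $|W|\setminus|U|$, and put $\omega=\one_Z\Lambda\varphi$. The product structure gives $\omega=0$ on $Z\setminus S$, and $\omega(p)=\pm\chi(W_p,U_p)$ for generic $p\in S$. Outside $Z$, the function $\Lambda\varphi$ is odd exactly on $\partial W$. Hence
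\[
\omega\equiv\Lambda\varphi+\one_{|U|}+\one_{|M|}+\one_Y\pmod2,
\]
where $Y$ is the closed part of the boundary in the definition of a cobordism. The operator $\Lambda$ takes each term on the right to an even function. So $\Lambda\omega$ is even, and the $k$-simplices of $S$ on which $\omega$ is odd form a cycle modulo $2$.

By Thom's theorem \cite{Th}, this cycle is represented by a map $\Sigma\to S$ from a closed $k$-manifold. Add the piece $\Sigma\times\mathbb P^{m+1}(\R)\times(0,1]$ to $W$. Now $\chi(W_p,U_p)$ is even. For an open $k$-cell $\sigma\subset S$ and a compact $(m+2)$-manifold $Q$, adding the piece $\sigma\times\mathrm{int}\,Q$ changes this function on $\sigma$ alone, by $\chi(\partial Q)=2\chi(Q)$. We can therefore make it zero.

\textit{Step III: surgery.} Apply Proposition \ref{prop:spheres} to the slices of $W$, and then Lemma \ref{lem:global}. We obtain an algebraic piece $U'$ and a cobordism from $U$ to $U'$. Its slice $T_p$ is $W_p$ minus $b(p)$ balls, and $U'_p$ is the union of $M_p$ and $b(p)$ spheres.

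The function $2\cdot\one_{\{ff'\leq0\}}$ is algebraically constructible. So $\chi(T_p)$ is good by Lemma \ref{lem:good}, as is $\chi(U_p)$. Since
\[
\chi(W_p,U_p)=\chi(T_p)-\chi(U_p)+(-1)^{m+1}b(p),
\]
the function $b$ is good.

\textit{Step IV: absorption.} Choose semialgebraically a point outside $E$ in every component of every slice of $U'$. Their Zariski closure is a finite family $A\subset U'\setminus E$. By Lemma \ref{lem:good}, $\#A_p-2b(p)$ is twice a good function. On a $k$-dimensional irreducible component $S'$ of $S$, write it generically as $2\sum_i\sgn g_i$, with each $g_i\neq0$.

Decrease $r_0$ so that it vanishes on the projections of the singular set of $S$ and of the zeros of the $g_i$ in $S'$. Define algebraic pieces
\begin{align*}
C&=\{(p,r,v)\mid p\in S',\ r\neq0,\ v^2=r(r_0(t(p))-r)\},\\
C_i&=\{(p,r,v,v')\mid(p,r,v)\in C,\ v'^2=g_i(p)\},
\end{align*}
with $\pi=p$. Their slices have $2$ and $2+2\,\sgn g_i$ points, respectively. For each $i$, add $C_i\times S^m$ and a copy of $C\times S^m$ to $U'$, and add the corresponding products with $D^{m+1}$ to the cobordism. Enlarge $A$ by one constant section of $C_i\times S^m$ and three constant sections of $C\times S^m$. This changes $\#A-2b$ by $-2\,\sgn g_i$. After doing so for all $S'$, we have $\#A=2b$.

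Apply Proposition \ref{prop:absorb} and Lemma \ref{lem:global}, obtaining an algebraic piece $U''$. Glue the cobordisms, reversed where necessary, into one from $U''$ to $M$. Its slice is obtained by $0$-surgeries from the union of a product, the reverse of $W_p$, and $W_p$. A cobordism followed by its reverse is bordant to a product. Thus, replacing $U$ by $U''$, we have $(**)$.

\textit{Step V: lowering the dimension.} By (C), there is a proper algebraic subset $\Delta_0\subset\R^k$ with the following property. Put $S_1=S\cap t^{-1}(\Delta_0)$, and take $r_0$ small with zero set $\Delta_0$. Over each component $\sigma$ of $S\setminus S_1$, the part $r\leq r_0(t)$ of $W$, minus a product neighborhood of $E\times[0,1]$, has the form $\sigma\times(0,1]\times W^0$. We have $\dim S_1<k$.

By $(**)$, there is a bordism $Q$, rel boundary, from $W^0$ to a product $W^1$. Replace $\sigma\times(0,\frac12]\times W^0$ with
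\[
\sigma\times\big(((0,\tfrac12]\times W^1)\cup Q\big).
\]
Extend $r$ using the interval coordinate, with value $r_0(t)/2$ on $Q$. Extend $\pi$ continuously with values in the convex hull of its old values on each slice. The new $W$ is a cobordism between the same pieces. It is a product wherever $\pi$ is near a point of $S\setminus S_1$ and $r$ is small. This product agrees with the one near $E\times[0,1]$.

In the completion $\overline U$, put
\[
U_1=\overline U\setminus\{r=0,\ \pi\in S_1\},\qquad E_1=E\cup(U_1\setminus U).
\]
Use the product structure to attach $(U_1\setminus U)\times[0,1]$ to $W$. This gives manifolds $W_1$ and $M_1$, to which $\pi$ and $r$ extend continuously. Replace $r$ by $r+\rho\circ\pi$, where $\rho$ is an equation of $S_1$. Then $U_1,M_1,W_1$ are pieces over $S_1$, and $|M_1|=|M|$. This proves $(*_{S_1})$.

\textit{Step VI: conclusion.} We reach $(*_\emptyset)$. Now $U$ and $M$ are closed manifolds sharing a neighborhood of $E$. Remove the interior of a common compact smooth neighborhood of $E$ from both, and glue the remainders into a closed manifold. Add an algebraic model of that manifold to $U$ \cite{To}. Then $U$ and $M$ are cobordant rel $E$.

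Apply Proposition \ref{prop:spheres} with $l=0$ and $y=0$. If it produces $b>0$ spheres, choose one point on each and $b$ points in $M\setminus E$, and apply Proposition \ref{prop:absorb}. We obtain a compact nonsingular variety $Y$, containing the algebraic set $E$, and semialgebraically diffeomorphic to $M$ rel $E$. Hence
\[
X\cong|M|\cong Y\cup_{\pi|_E}Z
\]
relative to $Z$, and (A) completes the proof.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:cong} and of the corollaries}

On the interior of a $k$-simplex $\sigma$, the link of a point is the join of $S^{k-1}$ and $\lk\,\sigma$. Therefore
\begin{equation}\label{eq:simplex}
\kappa=\tfrac12(-1)^k\big(\chi(\lk\,\sigma)-\chi(S^{d-k-1})\big).
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:pseudo}]
In a pseudomanifold, the link of a $(d-1)$-simplex is $S^0$, and the link of a $(d-2)$-simplex is a disjoint union of circles. So $\kappa$ is supported on the $(d-3)$-skeleton. If $X$ is algebraic, take the Zariski closure of this support and apply (B). Conversely, apply Theorem \ref{thm:main} with $A=Z$.
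\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cong}]
By \eqref{eq:simplex}, $\kappa$ is integer-valued, and it is divisible by $2^k$ on each open $k$-simplex with $k\geq2$. The function
\[
\Lambda\kappa=\big(1-\tfrac12\chi(S^{d-1})\big)\Lambda\one_X
\]
is even. So the edges on which $\kappa$ is odd form a graph $Z_0$ whose vertices all have even degree. Such a graph is a union of circles with some points identified, and it has an algebraic structure by (A).

By Lemma \ref{lem:skeleton}, this structure extends to a set $Z$ of dimension $d-1$ containing the $(d-1)$-skeleton. The function $\kappa-\one_{Z_0}$ is an integer combination of functions $2^{\dim\sigma}\one_\sigma$, with $\sigma\subset Z$ an open simplex. By (B), condition (i) of Theorem \ref{thm:main} holds.

Generically on $Z$, the function $n/2-1$ is a nonnegative multiple of $2^{d-1}$. It is therefore generically a sum of functions $2^{d-1}\one_G$, with $G$ a basic open set. By the theorem of Br\"ocker and Scheiderer \cite[Section 6.5]{BCR}, we can write $G=\{g_1>0,\dots,g_{d-1}>0\}$. Then $2^{d-1}\one_G$ generically counts the points of the cover $\{w_i^2=g_i\}$. The disjoint union of $Z$ and these covers gives condition (ii).
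\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:four}]
Necessity is Sullivan's theorem. In both cases, $\kappa$ vanishes outside the $1$-skeleton of a triangulation. By \eqref{eq:simplex}, Theorem \ref{thm:cong} gives sufficiency.
\end{proof}

\end{document}
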